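\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\r{\mathbb R}\def\s{\mathbb S}\def\h{\mathbb H}
\def\a{\mathfrak a}\def\g{\mathfrak g}\def\k{\mathfrak k}\def\p{\mathfrak p}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\begin{center}
{\bf\LARGE Stable CMC hypersurfaces in products\\[2mm] with a symmetric space}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\begin{quote}\small
\noindent{\bf Abstract.} Let $X$ be a simply connected space form or a noncompact rank one symmetric space, of dimension at least three, or one of the rank two spaces $SU^*(6)/Sp(3)$ and $E_{6(-26)}/F_4$. Let $P$ be any oriented Riemannian manifold. We show that a closed stable immersed hypersurface of constant mean curvature in $X\times P$ is invariant under the connected isotropy group of a point of $X$. We also prove that:
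\begin{enumerate}
\item in $\h^n\times\r$ and $\s^n\times\r$, $n\geq3$, such a hypersurface is an embedded rotational sphere or a slice,
\item in a product of noncompact rank one spaces of dimensions at least three, it is an embedded star-shaped sphere,
\item for noncompact $X$, isoperimetric regions have the same invariance.
\end{enumerate}

\smallskip
\noindent{\bf Keywords} Constant mean curvature, stability, symmetric spaces, isoperimetric regions.

\smallskip
\noindent{\bf Mathematics Subject Classification (2020)} 53A10, 53C42, 53C35, 49Q20.
\end{quote}

\section{Introduction}

A closed hypersurface of a Riemannian manifold has constant mean curvature (is CMC) exactly when its area is stationary under the deformations that keep the enclosed volume fixed. It is stable when the second variation of area along these deformations is nonnegative. Smooth boundaries of isoperimetric regions are stable, but a stable hypersurface need not be a minimizer, nor even embedded. Symmetrization and Alexandrov's reflection method therefore do not apply to it.

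Barbosa and do Carmo \cite{BdC} proved that round spheres are the only closed stable CMC hypersurfaces of Euclidean space, and with Eschenburg \cite{BdCE} they extended this to the other simply connected space forms. Viana \cite{Vi} treated real projective spaces. Most other classifications concern surfaces. Souam \cite{So} settled $\s^2\times\r$, and $\h^2\times\r$ for mean curvature at least $1/\sqrt2$. Torralbo and Urbano \cite{TU1} dealt with a range of Berger spheres. Recently, Espinar and Mira \cite{EM} classified the closed stable CMC surfaces of the Heisenberg space $\mathrm{Nil}_3$. In $\h^n\times\r$ and $\s^n\times\r$ with $n\geq3$ the isoperimetric regions are known \cite{HH,Pe}, and the stability of the rotational spheres has been studied \cite{LEN}. To our knowledge, whether these spaces contain other closed stable hypersurfaces was an open question.

A related problem goes back to Hsiang \cite{Hs}: is every isoperimetric region of a noncompact symmetric space invariant under an isotropy group? For products of Euclidean and real hyperbolic spaces this follows from reflections in hypersurfaces \cite{HH}. The other irreducible symmetric spaces have no such reflections. In rank one the question amounts to the Gromov--Ros conjecture. We are not aware of an answer for any irreducible space of higher rank.

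In this paper $X$ denotes one of the following spaces:
\begin{enumerate}[(A)]
\item $\r^n$ or $\s^n$, with $n\geq3$,
\item a noncompact symmetric space of rank one and dimension $n\geq3$, that is, a real, complex, quaternionic or octonionic hyperbolic space,
\item $SU^*(6)/Sp(3)$ or $E_{6(-26)}/F_4$.
\end{enumerate}
The second factor $P$ is a connected oriented Riemannian manifold without boundary, possibly a point. Our results are the following.
\begin{enumerate}
\item A closed stable CMC hypersurface immersed in $X\times P$ is invariant under the connected isotropy group of some point of $X$ (Theorem \ref{thm:sym}).
\item In $X\times\r$, with $X$ of type (A) or (B), it is an embedded rotational sphere or a slice (Theorem \ref{thm:line}). This answers the question above for all $n\geq3$. In a product of noncompact spaces of these types it is an embedded star-shaped sphere (Theorem \ref{thm:prod}).
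\item Hsiang's question has a positive answer for the spaces (B) and (C) and for their products (Theorem \ref{thm:iso}).
\end{enumerate}
The case of $\h^2\times\r$ and that of the remaining symmetric spaces are not settled here.

The proof has points in common with the work of Ainouz and Souam \cite{AS} on capillary hypersurfaces in a slab. They let the surface select its own axis, and test stability with a function whose vanishing expresses invariance about that axis. They also cut a Jacobi function along its zero set to show that a stable hypersurface is a graph. We follow this last step in Lemma \ref{lem:sign}. Their proof of invariance counts nodal domains, which requires a surface of genus zero. Ours uses a sum of second variations over a family of deformations that slide along the orbits of the isotropy group. Sums of this kind go back to Lawson and Simons \cite{LS} and Xin \cite{Xi}, and were used for minimal submanifolds of products in \cite{TU2}. The axis is chosen by a balancing argument in the manner of Hersch \cite{He}.

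\section{Preliminaries}

\subsection{The variational problem and stability}

Let $(M,g)$ be an oriented Riemannian manifold and $\psi:\Sigma\to M$ an immersion of a closed connected oriented hypersurface, with unit normal $N$ and second fundamental form $\sigma$. We assume that $h=\dv_\Sigma N$ is constant. The index form and the Jacobi operator are
\[
\mathcal I(u,v)=\int_\Sigma\langle\nabla u,\nabla v\rangle-(|\sigma|^2+\mathrm{Ric}(N))uv,
\qquad L=\Delta+|\sigma|^2+\mathrm{Ric}(N).
\]
The immersion is \emph{stable} if $\mathcal I(u,u)\geq0$ for every $u\in H^1(\Sigma)$ with $\int_\Sigma u=0$. The normal component $u$ of a Killing field satisfies $Lu=0$.

Let $W$ be a vector field on $M$ with flow $\Phi_s$, and let $\nu$ be a unit covector at some point. Denote by $J(s)$ the Jacobian of $\Phi_s$ at that point, and put
\[
E(s)=|\nu\circ(d\Phi_s)^{-1}|^2,\qquad \Psi(s)=J(s)\sqrt{E(s)}.
\]
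Then $\Psi(s)$ is the factor by which $\Phi_s$ multiplies area on the hyperplane $\ker\nu$. Primes will denote derivatives at $s=0$. Writing $g^{-1}$ for the metric on covectors and $\mathcal L$ for the Lie derivative, we have
\begin{equation}\label{eq:psi}
\begin{gathered}
J''=\dv\big((\dv W)W\big),\qquad (JE)''=\big((\mathcal L_W+\dv W)^2g^{-1}\big)(\nu,\nu),\\
\Psi''=\tfrac12(JE)''+\tfrac12J''-\tfrac14(E')^2.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:second}
Let $Z\subset M$ be a closed submanifold of codimension at least two, possibly empty. Suppose that $W$ vanishes on $Z$, is smooth away from $Z$, and satisfies locally $|\nabla^jW|\leq C\,d(\cdot,Z)^{1-j}$ for $j=0,1,2$. Then $\phi=\langle W,N\rangle$ is Lipschitz and, with $\nu=\langle N,\cdot\rangle$,
\[
\mathcal I(\phi,\phi)=\int_\Sigma\Psi''-h\int_\Sigma\phi\,\dv W .
\]
\end{lemma}

\begin{proof}
For smooth $W$ the two integrals are the second derivatives of area and of enclosed volume along the flow. The formula is then the second variation of $\mathrm{Area}-h\,\mathrm{Volume}$, see \cite{BdCE}.

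In general, multiply $W$ by a cutoff $\chi(d(\cdot,Z)/\epsilon)$ that vanishes near $Z$. The resulting fields satisfy the same bounds, uniformly in $\epsilon$. The integrands are controlled by $|W|^2$, $|\nabla W|^2$ and $|W||\nabla^2W|$, so they are uniformly bounded. Since $\psi^{-1}(Z)$ has measure zero, dominated convergence gives the result.
\end{proof}

\subsection{Some formulae for symmetric spaces}

We refer to \cite{Hel} for the structure theory. Fix $o\in X$. Let $K$ be its isotropy group in the full isometry group, and $K^0$ the identity component of $K$.

Assume first that $X$ is of type (B) or (C). Let $\g=\k\oplus\p$ be the Cartan decomposition, $\vartheta$ the Cartan involution, and $\a\subset\p=T_oX$ a maximal abelian subspace. The roots $\alpha$ have root spaces $\g_\alpha$ of dimension $m_\alpha$, and we identify them with vectors of $\a$. We extend the metric of $\p$ to $\g$ by $\langle U,V\rangle=-B(U,\vartheta V)$, where $B$ is a multiple of the Killing form. The metric is scaled as follows.
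\begin{itemize}
\item In case (B) the positive roots are $\alpha$ and possibly $2\alpha$, with $|\alpha|=1$. Their multiplicities are $m_1\geq2$ and $m_2\in\{0,1,3,7\}$. We put $Q=m_1+2m_2$.
\item In case (C) the root system is $A_2$, and $|\alpha|^2=2$ for each root. All multiplicities equal $m$, where $m=4$ or $m=8$.
\end{itemize}
For $U\in\g_\alpha$ put $T(U)=U+\vartheta U\in\k$ and $e(U)=U-\vartheta U\in\p$. Both have squared norm $2|U|^2$. Their images are denoted by $\k_\alpha$ and $\p_\alpha$. For $U\in\g_\gamma$ and $F\in\g_\beta$,
\begin{equation}\label{eq:norm}
|[U,F]|^2=-\langle\beta,\gamma\rangle|U|^2|F|^2
\quad\text{if $\beta-\gamma$ is neither a root nor zero.}
\end{equation}
Indeed, the adjoint of $\operatorname{ad}U$ is $-\operatorname{ad}\vartheta U$, while $[\vartheta U,F]=0$ and $[\vartheta U,U]=|U|^2\gamma$.

Let $K_\a$ be the subgroup of $K$ that fixes $\a$ pointwise. We need the following standard fact.
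\begin{quote}
$(*)$ For $\alpha>0$, the representations of $K_\a$ on the spaces $\k_\alpha\cong\p_\alpha$ are irreducible, nontrivial and pairwise inequivalent.
\end{quote}
In case (B) they are the usual representations of $O(n-1)$, $U(k-1)$, $Sp(k-1)Sp(1)$ and $Spin(7)$; in complex hyperbolic space, complex conjugation acts by $-1$ on the line $\p_{2\alpha}$. In case (C) they are the three actions $x\mapsto q_ix\bar q_j$ of $Sp(1)^3$ on the quaternions, or the three $8$-dimensional representations of $Spin(8)$.

Let $\a^+$ be the open positive Weyl chamber. The map $(k,H)\mapsto k\exp(H)\,o$ identifies $K^0/(K^0\cap K_\a)\times\a^+$ with the set of \emph{regular} points of $X$. The complement of this set has codimension at least three.

Choose an orthonormal basis $\{T_A\}$ of $\bigoplus_{\alpha>0}\k_\alpha$ adapted to the sum, and write $A\in\alpha$ when $T_A\in\k_\alpha$. Let $\{e_A\}$ be the corresponding basis of $\bigoplus_{\alpha>0}\p_\alpha$. We regard the $T_A$ as left invariant fields on $K^0$, with dual forms $\omega^A$. If $\partial_i$ is an orthonormal basis of $\a$, then
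\begin{equation}\label{eq:metric}
g^{-1}=\sum_i\partial_i\otimes\partial_i+\sum_Aw_A\,T_A\otimes T_A ,
\end{equation}
where $w_A=w_\alpha=s_\alpha^{-2}$ for $A\in\alpha$, and $s_\alpha=\sinh\alpha(H)$.

In cases (A) and (B) we write $r=d(o,\cdot)$, so that $\alpha(H)=r$. Case (A) is included by using the algebraic data of $\h^n$, with $s_\alpha=r$, or with $s_\alpha=\sin r$ and $0<r<\pi$.

We can now define the deformations. For $\alpha>0$ set
\[
f_\alpha=1\ \text{ in cases (A) and (B)},\qquad f_\alpha=\tanh\alpha(H)\ \text{ in case (C)},
\]
and put $f_{-\alpha}=-f_\alpha$. Let $\Lambda:\p\to\k$ be the linear map with $\Lambda\a=0$ and $\Lambda e(U)=f_\gamma T(U)$ for $U\in\g_\gamma$. Since $f$ is odd, this formula is consistent for roots $\gamma$ of either sign. For $a\in\p$ define
\begin{equation}\label{eq:W}
W_a=\Lambda\big(\Ad(k^{-1})a\big)=\sum_Af_Aa_AT_A,\qquad a_A=\langle\Ad(k^{-1})a,e_A\rangle .
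\end{equation}
This field descends to the regular set and is tangent to the orbits of $K^0$.

In a frame that is parallel along the geodesics from $o$, we have $W_a=-\sum_{\alpha>0}f_\alpha s_\alpha a_\alpha$, where $a_\alpha$ is the component of $a$ in $\Ad(k)\p_\alpha$. Hence $a\mapsto W_a$ is $K$-equivariant. In case (C) the field $W_a$ is smooth on $X$, because it is obtained by applying the even analytic function $-\sinh^2/\cosh$ of $\operatorname{ad}(\Ad(k)H)$ to $a$. In cases (A) and (B) it satisfies the bounds of Lemma \ref{lem:second} with $Z=\{o\}$, or $Z=\{\pm o\}$ for the sphere. We extend $W_a$ to $M=X\times P$ with zero component along $P$.

Finally, put $\varrho(H)=Qr$ in cases (A) and (B), where $Q=n-1$ in case (A), and put $\varrho(H)=m\sum_{\alpha>0}\log\cosh\alpha(H)$ in case (C). In all cases $\nabla\varrho=\sum_{\alpha>0}m_\alpha f_\alpha\,\alpha$.

\begin{proposition}\label{prop:trace}
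Let $x$ be a point of $X\times P$ whose projection to $X$ is regular, and let $a$ run over an orthonormal basis of $\p$ in the sums below. Denote by $J_a$, $E_a$, $\Psi_a$ the quantities associated with $W_a$ at $x$.
\begin{enumerate}[\sf (i)]
\item $\dv W_a=\langle\nabla\varrho(H),\Ad(k^{-1})a\rangle$. Moreover $\sum_a(\dv W_a)W_a=0$ and $\sum_aJ_a''=0$.
\item For every unit covector $\nu$ at $x$ we have $\sum_a\Psi_a''\leq0$. Equality implies that $\nu$ vanishes on the tangent space of the $K^0$-orbit of $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
By equivariance we may take $k=1$. The sums do not depend on the basis, so we choose one adapted to $\p=\a\oplus\bigoplus\p_\gamma$.

\emph{Step 1: first derivatives.} Write $[W_a,T_B]=\sum_AC_{AB}T_A$ modulo the Lie algebra of $K_\a$, and view $C$ as a linear map. The derivative of $\Ad(k^{-1})a$ along $T_B$ is $-[T_B,a]$. Therefore
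\[
C\,T_B=[\Lambda a,T_B]+\Lambda[T_B,a].
\]
Let $F\in\g_\beta$. For $a\in\a$ this gives
\begin{equation}\label{eq:Ca}
C\,T(F)=-f_\beta\,\beta(a)\,T(F).
\end{equation}
For $a=e(U)$ with $U\in\g_\gamma$, we use
\[
[T(U),T(F)]=-T([F,U])-T([F,\vartheta U]),\qquad [T(F),e(U)]=e([F,U])-e([F,\vartheta U]),
\]
and obtain
\begin{equation}\label{eq:Cp}
C\,T(F)=(f_{\beta+\gamma}-f_\gamma)\,T([F,U])-(f_\gamma+f_{\beta-\gamma})\,T([F,\vartheta U]).
\end{equation}
A term is omitted when $\beta\pm\gamma$ is not a root.

The volume density depends only on $H$, so $\dv W_a=-\operatorname{tr}C$. This equals $\langle\nabla\varrho,a\rangle$ in \eqref{eq:Ca}. It is zero in \eqref{eq:Cp}: in case (C) the map $C$ has no diagonal blocks, and in rank one the only possible one has coefficient $f_{2\alpha}+f_{-\alpha}=0$. Thus, for each vector of our basis, either $W_a$ or $\dv W_a$ vanishes at the point. Together with \eqref{eq:psi}, this proves (i).

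\emph{Step 2: reduction to one coefficient for each root.} Put
\[
\tau=\tfrac12\sum_a(\mathcal L_{W_a}+\dv W_a)^2g^{-1}.
\]
This tensor is $K$-invariant. The flows fix $H$ and the point of $P$. So if $\nu$ vanishes on the orbit, then $E_a$ is constant, and $\tau(\nu,\nu)=0$ by (i). By $(*)$ and Schur's lemma it follows that $\tau=\sum_{\beta>0}\kappa_\beta\sum_{A\in\beta}T_A\otimes T_A$ for some functions $\kappa_\beta(H)$. Now \eqref{eq:psi} gives
\begin{equation}\label{eq:sum}
\sum_a\Psi_a''=\sum_{\beta>0}\kappa_\beta\sum_{A\in\beta}\nu(T_A)^2-\frac14\sum_a(E_a')^2 .
\end{equation}

To compute $\kappa_\beta$, pair $\tau$ with the invariant tensor $b_\beta=\sum_{A\in\beta}\omega^A\otimes\omega^A$ and integrate over the orbit. The orbit is compact, $W_a$ is tangent to it, and $\dv W_a$ is also the divergence of $W_a$ on the orbit. We can therefore integrate by parts. The summed integrands are constant by invariance, and we get
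\[
2m_\beta\kappa_\beta=-\sum_a\big\langle S_a,\mathcal L_{W_a}b_\beta\big\rangle,\qquad
S_a=(\mathcal L_{W_a}+\dv W_a)g^{-1}.
\]
From \eqref{eq:metric} and \eqref{eq:W},
\begin{gather*}
S_a(\omega^A,\omega^B)=w_BC_{AB}+w_AC_{BA}+\delta_{AB}\,w_A\dv W_a,\\
S_a(\omega^A,dH_i)=-a_A\,\partial_if_A,\qquad
\mathcal L_{W_a}\omega^A=-\sum_BC_{AB}\,\omega^B+a_A\,df_A .
\end{gather*}
We insert these expressions and evaluate the terms with $a\in\a$ by \eqref{eq:Ca}. The result is
\begin{equation}\label{eq:kappa}
\begin{split}
\kappa_\beta={}&|\nabla f_\beta|^2+w_\beta f_\beta\,\langle\beta,\,2f_\beta\beta-\nabla\varrho\rangle\\
&+\frac1{m_\beta}\sum_{a\perp\a}\ \sum_{A\in\beta}\sum_BC_{AB}\,(w_BC_{AB}+w_\beta C_{BA}).
\end{split}
\end{equation}

\emph{Step 3: cases (A) and (B).} Take $\beta,\gamma>0$ in \eqref{eq:Cp}. The right-hand side vanishes unless $\beta=2\alpha$ and $\gamma=\alpha$, and then it equals $-2T([F,\vartheta U])\in\k_\alpha$. If $T(F)$ and $e(U)$ are unit vectors, then $|T([F,\vartheta U])|=1$ by \eqref{eq:norm}. Hence
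\[
\kappa_\alpha=-(Q-2)\,w_\alpha+4m_2\,w_{2\alpha},\qquad \kappa_{2\alpha}=-(2Q-8)\,w_{2\alpha}.
\]
If $m_2=0$, then only $\kappa_\alpha=-(n-3)w_\alpha\leq0$ occurs. If $m_2>0$, then $Q\geq4$ and $4w_{2\alpha}=w_\alpha/\cosh^2r\leq w_\alpha$. So $\kappa_{2\alpha}\leq0$ and $\kappa_\alpha\leq-(m_1+m_2-2)w_\alpha<0$.

For the unit vector $a=\alpha\in\a$, formula \eqref{eq:Ca} gives
\[
E_a'=-2\Big(w_\alpha\sum_{A\in\alpha}\nu(T_A)^2+2w_{2\alpha}\sum_{A\in2\alpha}\nu(T_A)^2\Big).
\]
Statement (ii) now follows from \eqref{eq:sum}.

\emph{Step 4: case (C).} Write $\beta=\gamma+\delta$, where $\gamma$ and $\delta$ are roots, not necessarily positive. Then $\langle\beta,\gamma\rangle=\langle\beta,\delta\rangle=1$, and the second term of \eqref{eq:kappa} equals
\[
w_\beta f_\beta\big(4f_\beta-m(2f_\beta+f_\gamma+f_\delta)\big).
\]

Take $U\in\g_\gamma$, $F\in\g_\delta$ and $G\in\g_\beta$, such that $a=e(U)$, $T_B=T(F)$ and $T_A=T(G)$ are basis vectors. Put $c=\langle T([F,U]),T(G)\rangle$. Then $\langle T([G,\vartheta U]),T(F)\rangle=-c$, and \eqref{eq:Cp} gives
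\[
C_{AB}=(f_\beta-f_\gamma)\,c,\qquad C_{BA}=(f_\gamma+f_\delta)\,c .
\]
By \eqref{eq:norm} we have $|T([F,U])|^2=1/2$, so the sum of $c^2$ over all choices of $U,F,G$ is $m^2/2$. The only other nonzero entries $C_{AB}$ with $A\in\beta$ and $a\perp\a$ arise by exchanging $\gamma$ and $\delta$. Adding the contributions, we find
\begin{align*}
\kappa_\beta={}&|\nabla f_\beta|^2-2(m-2)w_\beta f_\beta^2\\
&+\frac m2\Big(w_\delta(f_\beta-f_\gamma)^2+w_\gamma(f_\beta-f_\delta)^2-w_\beta(f_\gamma+f_\delta)^2\Big).
\end{align*}

Put $u_\alpha=\sech^2\alpha(H)\in(0,1)$. Then $|\nabla f_\beta|^2=2u_\beta^2$ and $w_\beta f_\beta^2=u_\beta$. The addition formula for $\tanh$ turns the three terms in the bracket into $u_\beta u_\gamma$, $u_\beta u_\delta$ and $u_\gamma u_\delta$. Thus
\begin{equation}\label{eq:rank2}
\kappa_\beta=2u_\beta^2-2(m-2)u_\beta+\frac m2\big(u_\beta u_\gamma+u_\beta u_\delta-u_\gamma u_\delta\big).
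\end{equation}
The last bracket is at most $u_\beta(u_\gamma+u_\delta-u_\gamma u_\delta)\leq u_\beta$. Since $m\geq4$,
\[
\kappa_\beta\leq u_\beta\Big(2u_\beta+4-\frac{3m}2\Big)<0 ,
\]
and (ii) follows again from \eqref{eq:sum}.
\end{proof}

\section{Stable CMC hypersurfaces in $X\times P$}

The proofs in \cite{BdC,BdCE} rest on a single test function, built from a conformal field of the ambient space. The spaces considered here have in general no suitable conformal field. We use instead the whole family $W_a$. For a good choice of the point $o$, all its members preserve volume to first order.

\begin{theorem}\label{thm:sym}
Let $X$ be of type {\rm(A)}, {\rm(B)} or {\rm(C)}, and let $\psi:\Sigma\to X\times P$ be a stable CMC immersion of a closed connected oriented hypersurface. Then there is a point $o\in X$ such that $\psi(\Sigma)$ is invariant under the connected isotropy group $K^0$ of $o$, acting on the first factor.
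\end{theorem}

\begin{proof}
For $o\in X$ and $a\in T_oX$, let $W_a^o$ be the field \eqref{eq:W} centered at $o$, and put $\phi_a=\langle W_a^o,N\rangle$. Define a continuous vector field $Y$ on $X$ by
\[
\langle Y(o),a\rangle=\int_\Sigma\phi_a .
\]
We first show that $Y$ has a zero.

Suppose that $X=\s^n\subset\r^{n+1}$. At the point $\cos r\,o+\sin r\,\theta$ we have $W_a^o=-\sin r\,(a-\langle a,\theta\rangle\theta)$. This field does not change when $o$ is replaced by $-o$. Hence $Y(-o)=Y(o)$ in $\r^{n+1}$. If $Y$ had no zero, then $Y/|Y|$ would be an even self-map of $\s^n$, so its degree would be even. But a unit tangent field is homotopic to the identity, which is a contradiction.

Suppose now that $X$ is noncompact. It is contractible and $\dim\Sigma>\dim P$, so $\psi(\Sigma)$ bounds a smooth singular chain in $M=X\times P$. The multiplicity $\mu$ of this chain is an integrable function with compact support. For locally Lipschitz fields $W$, Stokes' formula reads
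\[
\int_\Sigma\langle W,N\rangle=\int_M\mu\,\dv W .
\]

We claim that $V=\int_M\mu$ is not zero. Let $W$ be the position field of $X$ if $X=\r^n$, and the gradient of a Busemann function of $X$ otherwise. Then $\dv W$ is a positive constant, and $\nabla W$ is symmetric and nonnegative, of rank at least two. Therefore $\dv_\Sigma W>0$, and
\[
0<\int_\Sigma\dv_\Sigma W=h\int_\Sigma\langle W,N\rangle=h\,V\dv W .
\]
This proves the claim.

For $x=(k\exp(H)\,o,\,y)\in M$, put $\varrho(o,x)=\varrho(H)$. This is a Lipschitz function, and it tends to $+\infty$ when $o$ tends to infinity. The geodesic symmetry that exchanges $o$ and $k\exp(H)\,o$ shows that its gradient with respect to $o$ is $-\Ad(k)\nabla\varrho(H)$. Consider the $\mathcal C^1$ function
\[
F(o)=\int_M\mu(x)\,\varrho(o,x)\,dx .
\]
By Proposition \ref{prop:trace}(i), $\nabla F=-Y$. For a fixed point $x_0$, the difference $F(o)-V\varrho(o,x_0)$ is bounded. So $F/V$ attains its minimum, and $Y$ vanishes there.

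From now on let $o$ be a zero of $Y$. Every $\phi_a$ has mean zero, so $\mathcal I(\phi_a,\phi_a)\geq0$. Almost every point of $\Sigma$ projects to a regular point of $X$. By Lemma \ref{lem:second} and Proposition \ref{prop:trace}(i),
\[
0\leq\sum_a\mathcal I(\phi_a,\phi_a)=\int_\Sigma\sum_a\Psi_a''.
\]
By Proposition \ref{prop:trace}(ii), $N$ is orthogonal to the orbits of $K^0$ almost everywhere. So the Killing fields of $K^0$ are everywhere tangent to $\psi$. They induce complete vector fields on the closed manifold $\Sigma$, and $\psi(\Sigma)$ is invariant.
\end{proof}

\section{Stable CMC hypersurfaces in $X\times\r$ and in products of rank one spaces}

Invariance alone does not determine the shape of a hypersurface. For instance, $\s^n\times\r$ contains rotational CMC hypersurfaces diffeomorphic to $\s^{n-1}\times\s^1$, see \cite{Pe}. We rule out such examples by cutting a Jacobi function along its zero set, as in \cite[Sections 3 and 4]{AS}.

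Throughout this section $X$ is of type (A) or (B), and $\psi$ and $o$ are as in Theorem \ref{thm:sym}. We use polar coordinates $(r,\theta)$ about $o$, where $\theta$ is a unit vector of $T_oX$. The \emph{axis} is $\{o\}\times P$, together with $\{-o\}\times P$ if $X=\s^n$. Let $\Sigma^\circ$ be the set of points of $\Sigma$ that are not mapped to the axis.

The universal cover of $K^0$ acts on $\Sigma$, and $\psi$ and $N$ are equivariant. The group $K^0$ is transitive on the unit sphere of $T_oX$. So the component of $N$ along $X$ has the form $N_r\,\partial_r$ on $\Sigma^\circ$, where $N_r$ is constant on orbits. At the other points of $\Sigma$ this component is fixed by $K^0$, and hence it is zero.

\begin{lemma}\label{lem:sign}
Either $N_r$ vanishes identically, or it has a fixed strict sign on $\Sigma^\circ$.
\end{lemma}

\begin{proof}
For $0\neq a\in T_oX$, the infinitesimal transvection with value $a$ at $o$ has radial component $\langle a,\theta\rangle$. Therefore
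\[
u=\langle a,\theta\rangle N_r
\]
extends to a smooth solution of $Lu=0$ on $\Sigma$, which vanishes outside $\Sigma^\circ$.

Suppose that $N_r$ takes both signs. Along each orbit in $\Sigma^\circ$ the vector $\theta$ takes all values. So the two open sets $\Omega_\pm=\{N_r>0,\ \pm\langle a,\theta\rangle>0\}$ are nonempty, and $u$ vanishes on their boundaries. Let $u_\pm$ be equal to $u$ on $\Omega_\pm$ and to zero elsewhere. These functions are Lipschitz, and $\mathcal I(u_\pm,u_\pm)=\mathcal I(u,u_\pm)=0$.

Choose $c$ so that $v=u_++cu_-$ has mean zero. Then $\mathcal I(v,v)=0$. By stability, $v$ minimizes $\mathcal I$ among functions of mean zero, so $Lv$ is constant. But $v$ vanishes on the nonempty open set $\{N_r<0\}$. Hence $Lv=0$, and unique continuation \cite{Ar} gives $v\equiv0$. This is a contradiction.

We may therefore assume that $N_r\geq0$. If $N_r(p)=0$ at some $p\in\Sigma^\circ$, take $a=\theta(p)$. Then $u\geq0$ near $p$ and $u(p)=0$. The strong maximum principle and unique continuation give $u\equiv0$, and so $N_r\equiv0$.
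\end{proof}

\begin{theorem}\label{thm:line}
Let $X$ be of type {\rm(A)} or {\rm(B)}, and let $\psi:\Sigma\to X\times\r$ be a stable CMC immersion of a closed connected oriented hypersurface. Then one of the following holds.
\begin{enumerate}[\sf (i)]
\item $X=\s^n$ and $\psi(\Sigma)$ is a slice $\s^n\times\{t\}$.
\item $\psi$ is an embedding onto a rotational sphere $\{r=\rho(t),\ t_0\leq t\leq t_1\}$ about some vertical line, with $\rho(t_0)=\rho(t_1)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $N_r\equiv0$, then $N$ is vertical and $\psi$ covers a slice. Then $X$ is compact, and (i) holds.

Otherwise the height function $t$ satisfies $|\nabla t|=|N_r|>0$ on $\Sigma^\circ$, by Lemma \ref{lem:sign}. Near a point of $\Sigma\setminus\Sigma^\circ$ the hypersurface is a radial graph over a ball of $X$, with nonzero slope away from the center. So there are finitely many such points, each is a strict local extremum of $t$, and $\Sigma^\circ$ is connected.

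Every gradient line of $t$ in $\Sigma^\circ$ runs from a local minimum to a local maximum. The set of points whose gradient line ends at a given extremum is open. By connectedness, $t$ has exactly one local minimum and one local maximum. The other level sets are therefore all diffeomorphic, and they are connected.

The function $r$ is constant on each of these level sets, because $N$ lies in the span of $\partial_r$ and $\partial_t$. So $\psi$ maps each of them onto a distance sphere of a slice, as a covering map. Since $n\geq3$, the covering is a diffeomorphism. Hence $\psi$ is an embedding of a sphere, of the form $r=\rho(t)$.

It remains to exclude the possibility that $X=\s^n$ and that one extremum lies over $o$ and the other over $-o$. In that case $\Sigma$ is homologous to a slice, so $\int_\Sigma\langle N,\partial_t\rangle\neq0$. Integrating $\Delta t=-h\langle N,\partial_t\rangle$ gives $h=0$. Then $t$ is harmonic, hence constant, which is a contradiction. After replacing $o$ by $-o$ if necessary, we obtain (ii).
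\end{proof}

\begin{theorem}\label{thm:prod}
Let $M=X_1\times\dots\times X_l$, where each $X_i$ is a noncompact space of type {\rm(A)} or {\rm(B)}. A closed connected oriented stable CMC hypersurface immersed in $M$ is an embedded sphere. It is star-shaped about a point $(o_1,\dots,o_l)$, and invariant under the product of the connected isotropy groups of the points $o_i$. For $l=1$ it is a geodesic sphere.
\end{theorem}

\begin{proof}
Theorem \ref{thm:sym}, applied to each factor, gives the points $o_i$ and the invariance. Let $r_i$ be the distance to $o_i$ in $X_i$. The function $r_i^2$ is strictly convex on $X_i$, so
\[
0<\int_\Sigma\dv_\Sigma(r_i\partial_{r_i})=h\int_\Sigma r_iN_{r_i}.
\]
In particular $h\neq0$, and we orient $\Sigma$ so that $h>0$. By Lemma \ref{lem:sign}, $N_{r_i}>0$ wherever $r_i>0$.

The $r_i$ cannot all vanish at a point of $\Sigma$, since $N$ would be zero there. So $\Sigma$ is transversal to the radial field $\sum_ir_i\partial_{r_i}$ of $M$. The radial projection of $\Sigma$ to the unit tangent sphere at $(o_1,\dots,o_l)$ is then a covering map. This sphere is simply connected, so the projection is a diffeomorphism.
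\end{proof}

\section{Isoperimetric regions}

Isoperimetric regions in a homogeneous manifold exist for every volume and are bounded, see \cite{Ri}. Their boundaries may have singularities in dimension eight or more, so Theorem \ref{thm:sym} does not apply to them directly. However, Proposition \ref{prop:trace} is a pointwise statement, and it applies to sets of finite perimeter.

In rank one, Theorem \ref{thm:iso} below contains the Gromov--Ros conjecture, on which partial results were obtained by Silini \cite{Si}. We recall, but have not been able to verify, that a proof of this conjecture has been announced by D.~Kalaj, also using angular deformations about a median. We claim no priority for the case where $X$ has rank one and $P$ is a point. The case of the spaces (C) does not reduce to rank one.

\begin{theorem}\label{thm:iso}
Let $X$ be a noncompact space of type {\rm(A)}, {\rm(B)} or {\rm(C)}. Let $\Omega\subset X\times P$ be a bounded set of finite perimeter and positive volume, with compact closure, which minimizes perimeter among the sets of the same volume. Then, up to a null set, $\Omega$ is invariant under the connected isotropy group of a point of $X$.

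In particular, every isoperimetric region of a product of such spaces is invariant under the connected isotropy group of one of its points. In a space of type {\rm(B)} it is a geodesic ball.
\end{theorem}

\begin{proof}
Let $o$ be a minimum point of $o\mapsto\int_\Omega\varrho(o,x)\,dx$. As in the proof of Theorem \ref{thm:sym}, we have $\int_\Omega\dv W_a=0$ for every $a\in T_oX$.

Let $\Phi^a$ be the time one map of $W_a$. It is a locally bi-Lipschitz homeomorphism. It is smooth over the regular set of $X$, whose complement is negligible for both volume and perimeter. Choose a smooth compactly supported field $W$ with $\int_\Omega\dv W\neq0$, and let $G_s$ be its flow.

Denote by $\mathcal A(a,s)$ and $\mathcal V(a,s)$ the perimeter and the volume of $G_s(\Phi^a(\Omega))$. They are integrals of the corresponding Jacobians over the reduced boundary $\partial^*\Omega$ and over $\Omega$. The integrands are smooth in $(a,s)$, with uniformly bounded derivatives near $(0,0)$. In cases (A) and (B) this holds because $\Phi^a$ acts on the variable $\theta$ alone and independently of $r$. So $\mathcal A$ and $\mathcal V$ are smooth.

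At $(0,0)$ we have $\nabla_a\mathcal V=0$ and $\partial_s\mathcal V\neq0$. Moreover $\Delta_a\mathcal V=\int_\Omega\sum_aJ_a''=0$, by Proposition \ref{prop:trace}(i). The equation $\mathcal V(a,s)=\mathcal V(0,0)$ therefore defines a function $s(a)$ near $a=0$, with $\nabla s(0)=0$ and $\Delta s(0)=0$.

The function $a\mapsto\mathcal A(a,s(a))$ has a minimum at $0$. Its Laplacian there is
\[
\Delta_a\mathcal A(0,0)=\int_{\partial^*\Omega}\sum_a\Psi_a''\geq0 .
\]
By Proposition \ref{prop:trace}(ii), the normal of $\partial^*\Omega$ is orthogonal to the orbits of $K^0$ almost everywhere. So the characteristic function of $\Omega$ has zero distributional derivative along every Killing field of $K^0$, and $\Omega$ is invariant. For a product, we apply this to each factor.

If $X$ is of type (B) and $P$ is a point, then $\Omega$ is a union of concentric shells. Its perimeter is at least the area of its outermost sphere. The areas of geodesic spheres increase strictly with the radius, so $\Omega$ must be a ball.
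\end{proof}

\begin{remark}
The restrictions on $X$ enter through the sign of $\kappa_\beta$. For $X=\h^2$, Step 3 gives $\kappa_\alpha=w_\alpha>0$. For $SL(3,\r)/SO(3)$ and $SL(3,\mathbb C)/SU(3)$, where $m=1$ and $m=2$, the right-hand side of \eqref{eq:rank2} is positive near $H=0$. The argument gives no information in these cases. In particular, it does not decide the range of mean curvatures between $1/2$ and $1/\sqrt2$ in $\h^2\times\r$ left open in \cite{So}.
\end{remark}

\end{document}
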